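# Locally analytic modular symbols and exceptional zeros of finite slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Sun interpolated the modular symbols of nearly ordinary cohomology classes on a spherical pair. For Borel subgroups, we extend their theorem to finite slope, to families, and from values to leading Taylor coefficients. We apply this to Rankin–Selberg L-functions for $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$ and to standard L-functions of symplectic type for $\mathrm{GL}_{2n}$, at non-critical refinements of any weight and ramification. Over any number field we bound the order of an exceptional zero from below. For polarized representations over totally real or CM fields, we deform the $p$-adic L-function in all polarized weight directions and prove the exceptional zero formula of Greenberg and Benois, with Fontaine–Mazur $\mathcal L$-invariants.

## 1. Introduction

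Liu and Sun [LS, Theorem 1.5] proved that the modular symbols of a nearly ordinary class are the values of a bounded measure. They deduced $p$-adic L-functions with explicit modifying factors at $p$, and located the exceptional zeros, where these factors vanish.

At an exceptional zero the interpolation formula reads $0=0$. Greenberg [Gr] and Benois [Be] conjectured that the complex L-value reappears in the leading Taylor coefficient, multiplied by an $\mathcal L$-invariant. Central exceptional zeros come from Steinberg blocks at $p$, and such a block can be nearly ordinary only when the corresponding entries of the highest weight are equal. In all other weights the conjecture lies outside the nearly ordinary theory, as it does for modular forms of weight greater than $2$. Our aim is an interpolation theorem that reaches these cases.

### 1.1. Some notations

Let $k$ be a number field. Identify $\mathbb C$ with $\overline{\mathbb Q}_p$, and let $E/\mathbb Q_p$ be a finite extension, enlarged whenever necessary. Let $\mathsf H\subset\mathsf G$ be Weil restrictions of split reductive groups over $k$, with a homomorphism $\jmath:\mathsf H\to\mathrm{Res}_{k/\mathbb Q}\mathbb G_m$. As in [LS], the map between their arithmetic manifolds is assumed proper, and $i_0$ is the dimension of the manifolds of $\mathsf H$.

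Write $G,H$ for the groups of $\mathbb Q_p$-points. Let $B=TN\subset G$ be a Borel subgroup such that $BH$ is open, $S:=B\cap H\subset T$ and $\jmath(S)=1$. Put
$$X=B\backslash G,\qquad O=B\backslash BH.$$
The positive roots are those of the Borel subgroup opposite to $B$. Each root $\alpha$ belongs to one prime $\mathfrak p\mid p$ and has a coroot $\alpha^\vee:k_{\mathfrak p}^\times\to T$. Fix $t\in T$ with $v_p(\alpha(t))\ge1$ for all positive $\alpha$, and put $\mathrm{ord}=\sum_{\mathfrak p}\mathrm{ord}_{\mathfrak p}$.

Let $\mathcal A$ be the space of locally analytic functions on $k^\times\backslash\mathbb A_k^\times$ with a fixed ramification type away from $p$. The Hecke characters $\chi$ below have this type. If $\chi$ is algebraic of weight $w^{-1}$, then $\chi^\flat=(w_\infty\chi)w_p^{-1}\in\mathcal A$. For a distribution $\mathscr L$ and a continuous homomorphism $\ell:k^\times\backslash\mathbb A_k^\times\to E$, put
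$$\mathscr L(\chi^\flat\exp(s\ell))=\sum_j\mathscr L(\chi^\flat\ell^j)\,s^j/j!.$$

### 1.2. Locally analytic classes

Let $R$ be an affinoid $E$-algebra and $\delta:T\to R^\times$ a continuous character. Let $I(\delta)$ be the space of locally $\mathbb Q_p$-analytic functions $F:G\to R$ with $F(bg)=\delta(b)F(g)$. In Section 3 we attach $p$-arithmetic homology groups $\mathbf H_i(M)$ to every $G$-module $M$. A *locally analytic class* is an $R$-linear map $\kappa:\mathbf H_{i_0}(I(\delta))\to R$.

Call $\delta$ *classical* if $R=E$ and $\delta=\delta^{\rm sm}\mu$, with $\delta^{\rm sm}$ smooth and $\mu$ dominant algebraic. Then $I=I(\delta)$ contains $I^{\rm sm}\otimes V^\vee$, the product of the smooth induction of $\delta^{\rm sm}$ and the algebraic induction of $\mu$.

A simple root $\alpha$ is *special* if $\delta^{\rm sm}\circ\alpha^\vee=1$. In that case $\delta^{\rm sm}$ extends to the minimal parabolic $P_\alpha\supsetneq B$ attached to $\alpha$. Let $I_\alpha\subset I$ be the locally analytic induction of $\delta^{\rm sm}\otimes(\mathrm{Ind}_B^{P_\alpha}\mu)^{\rm alg}$. It contains $I_\alpha^{\rm sm}\otimes V^\vee$, where $I^{\rm sm}_\alpha$ is the smooth induction of $\delta^{\rm sm}$ from $P_\alpha$.

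For $\psi\in\mathrm{Hom}(T,E)$, the module $I(\delta(1+s\psi))$ over $E[s]/s^2$ is a self-extension of $I$. It gives an extension of $I_\alpha$ by $I/I_\alpha$, which is linear in $\psi$ and splits when $\psi$ extends to $P_\alpha$. So it depends only on $\ell=\psi\circ\alpha^\vee$. Denote its connecting map by
$$\partial_{\alpha,\ell}:\mathbf H_{i_0+1}(I_\alpha)\to\mathbf H_{i_0}(I/I_\alpha).$$
An element $q\in k_{\mathfrak p}^\times\widehat\otimes E$ with $\mathrm{ord}(q)=1$ is a *period of $\kappa$ at $\alpha$* if $\kappa$ factors through a functional $\kappa_\alpha$ on $\mathbf H_{i_0}(I/I_\alpha)$ such that $\kappa_\alpha\partial_{\alpha,\ell}=0$ whenever $\ell(q)=0$.

### 1.3. Modular symbols

Assume $\delta(S)=1$, and first let $\delta$ be classical. A character $\chi$ of weight $w^{-1}$ is *balanced* if some $\lambda_w\in V^\vee$ satisfies $\lambda_w(1)=1$ and $\lambda_w(gh)=w_p(\jmath h)\lambda_w(g)$ for $h\in H$. The restriction of $\kappa$ to $I^{\rm sm}\otimes V^\vee$ then has a classical modular symbol
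$$\mathscr M_\kappa(\chi,\cdot):H_0(H,I^{\rm sm}\otimes\chi_p)\to E.$$
For a smooth character $\omega$ of $k_p^\times$, put $\Phi_\omega(bh)=\delta^{\rm sm}(b)\omega(\jmath h)^{-1}$. Let $f_\omega\in H_0(H,I^{\rm sm}\otimes\omega)$ be the class of $u\Phi_\omega$, where $u\in C_c^\infty(O)$ has integral $1$.

Part (c) below uses three notions about the boundary divisors of $O$, defined in Section 4.2. A set of divisors is *exceptional* if $\Phi_{\chi_p}$ extends across it. A *residue class* expresses the class of $u$ as an iterated boundary from their intersection. A *flip* exchanges two divisors attached to the same simple root.

**Theorem 1.1.** *(a) Every locally analytic class $\kappa$ has a canonical distribution $\mathscr L_\kappa:\mathcal A\to R$, compatible with specialization. If $R=E$, its order of growth is at most $v_p(\delta(t))$.*

*(b) If $\delta$ is classical and $\chi$ is balanced, then $\mathscr L_\kappa(\chi^\flat)=\mathscr M_\kappa(\chi,f_{\chi_p})$.*

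*(c) Let $J$ be a set of $e$ divisors that is exceptional for $\chi$ and has a residue class. Then $\mathscr L_\kappa(\chi^\flat\exp(s\ell))=O(s^e)$ for every $\ell$. Suppose also that the members of $J$ can be moved one after another by exceptional flips at roots $\alpha_1,\dots,\alpha_e$, at which $\kappa$ has periods $q_1,\dots,q_e$. Then*
$$\mathscr L_\kappa(\chi^\flat\exp(s\ell))=\ell(q_1)\cdots\ell(q_e)\,\mathscr M_\kappa(\chi,f_J)\,s^e+O(s^{e+1}).$$
*Here $f_J\in H_0(H,I^{\rm sm}\otimes\chi_p)$ is independent of $\kappa$ and $\ell$. Every formal family $P_s$ of $H$-invariant functionals on $I^{\rm sm}\otimes\chi_p\exp(s\,\mathrm{ord})$ satisfies*
$$P_s(f_{\chi_p\exp(s\,\mathrm{ord})})=P_0(f_J)\,s^e+O(s^{e+1}).\tag{1.1}$$

Section 2 states the applications. Section 3 develops the homology groups, and Section 4 proves Theorem 1.1. Section 5 constructs families and computes periods. Sections 6 and 7 treat the two families of L-functions.

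## 2. $p$-adic L-functions and exceptional zeros

### 2.1. Refinements

Let $\Pi$ be a regular algebraic cuspidal representation with coefficient system $V^\vee$, in one of two settings from [LS].

* **(I)** $\mathsf G$ comes from $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$, $\mathsf H$ comes from $\mathrm{GL}_{n-1}$, and $\jmath=\det$.
* **(II)** $\mathsf G$ comes from $(\mathrm{GL}_{2n}\times\mathrm{GL}_1)/\{(a,a^n)\}$, and $\Pi=\pi\boxtimes\eta^{-1}$, where $\pi$ has an $\eta$-Shalika model. The group $\mathsf H$ comes from $(\mathrm{GL}_n\times\mathrm{GL}_n)/\mathrm{GL}_1$, embedded by $(\mathrm{diag}(g_1,g_2),\det g_2)$, and $\jmath=\det g_1/\det g_2$.

Up to conjugation, $B$ is lower triangular. A *refinement* is a classical $\delta$ with a surjection $I^{\rm sm}\to\Pi_p$. At $\mathfrak p$, write $I^{\rm sm}$ as the normalized induction of characters $\xi_i$, together with characters $\xi'_j$ for the second factor in (I). We always assume that the refinement is *regular*: the $\xi_i$ are distinct, and so are the $\xi'_j$. In (II) we also require $\xi_i\xi_{2n+1-i}=\eta_{\mathfrak p}$. The $i$-th root is special exactly when $\xi_i=\xi_{i+1}|\cdot|$.

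We call $(\Pi,\delta)$ *polarized* if the following hold.

* The field $k$ is totally real or CM, with complex conjugation $c$. In (II) it is totally real.
* Each factor $\pi$ on $\mathrm{GL}_m$ satisfies $\pi^c\cong\pi^\vee\otimes\eta$ and $\delta_i\cdot(\delta_{m+1-i}\circ c)=\eta^\flat_p$ for an algebraic Hecke character $\eta$. In (II) this is the given $\eta$.
* If $k$ is CM, then $\eta=\eta_0\circ N_{k/k^+}$ with $\eta_{0,v}(-1)$ independent of $v\mid\infty$. If $k$ is totally real, then $\eta^\flat_\infty=1$. The latter is automatic for odd $m$ and for symplectic type.

Such a $\pi$ is essentially tempered. It has a Galois representation $\rho$ whose Weil–Deligne representation at $\mathfrak p$ is that of $\pi_{\mathfrak p}|\det|^{(1-m)/2}$, monodromy included [BLGGT, Ca]. The refinement therefore triangulates the $(\varphi,\Gamma)$-module of $\rho$ at $\mathfrak p$.

**Definition 2.1.** The refinement is *non-critical* if the inclusions $I^{\rm sm}\otimes V^\vee\subset I$ and $I_\alpha^{\rm sm}\otimes V^\vee\subset I_\alpha$, for $\alpha$ special, induce isomorphisms on the $\Pi$-parts of homology, for both support conditions of Section 3.1. In the polarized case we also require that the triangulation have parameters $\delta_i\,\mathrm{cyc}^{1-i}$, where $i=1$ is the submodule and $\mathrm{cyc}(x)=N(x)|x|$.

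By Corollary 3.2, all this holds if $\delta$ has *small slope*. This means that for each factor, each $\mathfrak p$, each $i<m$ and each embedding $\iota$ of $k_{\mathfrak p}$,
$$v_p\big((\delta_1\cdots\delta_i)(\varpi_{\mathfrak p})\big)<(\mu_i^\iota-\mu_{i+1}^\iota+1)\,v_p(\varpi_{\mathfrak p}).$$
Nearly ordinary refinements are those for which the left sides vanish.

Let $(\Pi,\delta)$ be polarized and non-critical, and let $\alpha$ be a special root. The corresponding rank two subquotient of the triangulation has a class in $H^1(\mathcal R(x^a\mathrm{cyc}))$, where $\mathcal R$ is the Robba ring and $a=(a_\iota)\ge0$. The inclusion $\mathcal R(x^a\mathrm{cyc})\subset\mathcal R(\mathrm{cyc})$ is an isomorphism on cohomology, because weight $0$ does not occur in the quotient. Kummer theory thus places the class in $k_{\mathfrak p}^\times\widehat\otimes E$. Its valuation is nonzero because the monodromy is nonzero. Let $q_\alpha^{\rm Gal}$ be its multiple of valuation $1$. For $k_{\mathfrak p}=\mathbb Q_p$, the number $\log_pq_\alpha^{\rm Gal}$ is the Fontaine–Mazur $\mathcal L$-invariant.

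### 2.2. Modifying factors

Put
$$A(\chi)=\frac{\Upsilon_\infty(\chi_\infty)\,L(\frac12,\Pi\times\chi)}{\mathscr G(\chi)\,\Omega_\Pi(\chi^\flat_\infty)},$$
where the factor at infinity, the product $\mathscr G$ of Gauss sums and the period are those of [LS, Theorems 2.10 and 2.16]. In (II) the L-function is that of $\pi\otimes\chi$.

The modifying factor is $\Upsilon=\prod_{\mathfrak p}\Upsilon_{\mathfrak p}$. With $\omega_{ij}=\xi_i\xi'_j\chi_{\mathfrak p}$, its local factors in (I) and (II) are
$$\frac{\prod_{i>j,\,i+j\le n}\omega_{ij}(-1)}{L(\frac12,\Pi_{\mathfrak p}\times\chi_{\mathfrak p})\prod_{i+j\le n}\gamma(\frac12,\omega_{ij})}
\qquad\text{and}\qquad
\frac{1}{L(\frac12,\pi_{\mathfrak p}\otimes\chi_{\mathfrak p})\prod_{i\le n}\gamma(\frac12,\xi_i\chi_{\mathfrak p})}.$$

At each $\mathfrak p$ we form a list of characters:

* in (I), $\omega^{(2i-1)}=\omega_{i,n-i}$ and $\omega^{(2i)}=\omega_{i+1,n-i}$ for $1\le i<n$;
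* in (II), $\omega^{(1)}=\xi_n\chi_{\mathfrak p}$ and $\omega^{(2)}=\xi_{n+1}\chi_{\mathfrak p}$.

Consecutive entries are exchanged by the reflection in a simple root. An index $r$ is *exceptional* if $\omega^{(r)}=|\cdot|^{1/2}$ for odd $r$, or $\omega^{(r)}=|\cdot|^{-1/2}$ for even $r$. A *run* is a maximal interval of exceptional indices. Put
$$e=\sum_{\mathfrak p}\ \sum_{\text{runs}}\lceil\text{length}/2\rceil.$$
If all runs have even length, cutting them into consecutive pairs gives a set $\mathcal E$ of $e$ special roots. Let $\Upsilon^*(\chi_p)$ be the coefficient of $s^e$ in $\Upsilon(\chi_p\exp(s\,\mathrm{ord}))$.

### 2.3. The results

**Theorem 2.2.** *Let $\delta$ be a non-critical refinement of $\Pi$. The cuspidal class of $\Pi$ extends to a locally analytic class. Its distribution $\mathscr L_{\Pi,\delta}$ has order at most $v_p(\delta(t))$ and has the following properties, for all balanced $\chi$ and all $\ell$.*

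*(a) $\mathscr L_{\Pi,\delta}(\chi^\flat)=\Upsilon(\chi_p)A(\chi)$, and $\mathscr L_{\Pi,\delta}(\chi^\flat\exp(s\ell))=O(s^e)$.*

*(b) If $(\Pi,\delta)$ is polarized and all runs have even length, then*
$$\mathscr L_{\Pi,\delta}(\chi^\flat\exp(s\ell))=\prod_{\alpha\in\mathcal E}\ell(q_\alpha^{\rm Gal})\cdot\Upsilon^*(\chi_p)A(\chi)\,s^e+O(s^{e+1}).\tag{2.1}$$

*(c) In case (I), over any number field and without polarization, (2.1) holds for even runs with $q_\alpha^{\rm Gal}$ replaced by an automorphic period. This period depends only on $\Pi,\delta,\alpha$ and the sign $\chi^\flat_\infty$.*

For nearly ordinary $\delta$, part (a) identifies $\mathscr L_{\Pi,\delta}$ with the measure of [LS], up to their constant $\Omega_{\Pi'_p}$.

**Theorem 2.3.** *Let $(\Pi,\delta)$ be polarized and non-critical, and restrict all distributions to one archimedean sign. There are a polydisc $\Omega$ around $\mu$ in the full space of polarized weights, a deformation $\delta_\Omega$ of $\delta$, and an $\mathcal O(\Omega)$-valued distribution that specializes to $\mathscr L_{\Pi,\delta}$. For a Zariski dense set of $x\in\Omega$, the character $\delta_x$ is a small slope refinement of a polarized cuspidal $\Pi_x$, and the specialization is the distribution of a cuspidal class of $\Pi_x$.*

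The specialization at $x$ thus interpolates $\Upsilon A$ for $\Pi_x$, up to a constant and the normalized local zeta integrals at the primes dividing the tame level.

Say that $\delta$ has *consecutive segments* if $\xi_i=\xi_j|\cdot|$ implies $j=i+1$, and likewise for $\xi'$.

**Lemma 2.4.** *Suppose that $\delta$ has consecutive segments and that the local L-factors of $\Pi\times\chi$ and of its dual at $p$ are finite at $\frac12$. Then all runs have even length and $\Upsilon^*(\chi_p)\ne0$.*

*Proof.* Consider (I). The finiteness says that monodromy maps the $|\cdot|^{-1/2}$-isotypic part of the Weil–Deligne representation bijectively to the $|\cdot|^{1/2}$-isotypic part. Monodromy sends the line $\omega_{ij}$ into the lines $\omega_{i-1,j}$ and $\omega_{i,j-1}$. Hence each run has as many odd as even indices. Moreover, $|\cdot|^{-1/2}$ occurs on the diagonal $i+j=d+1$ as often as $|\cdot|^{1/2}$ occurs on $i+j=d$.

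The function $\gamma(\frac12,\omega)^{-1}$ has a simple zero at $|\cdot|^{1/2}$, a simple pole at $|\cdot|^{-1/2}$, and no other zero or pole. All contributions to the order of $\Upsilon$ therefore cancel, except the $e$ zeros with $i+j=n$. Case (II) is the same with one index. ∎

For polarized $\Pi$ at the centre of the functional equation, the finiteness hypothesis follows from temperedness. The extension matrix of the subquotient formed by the exceptional indices is bidiagonal, with diagonal entries the $q_\alpha^{\rm Gal}$, $\alpha\in\mathcal E$. So the product in (2.1) is the ratio $\det\ell/\det\mathrm{ord}$ that defines the local $\mathcal L$-invariant of Greenberg and Benois. For cyclotomic $\ell$, formula (2.1) is their conjecture at the central point, for non-critical polarized refinements with consecutive segments.

**Example 2.5.** Let $\mathbf f,\mathbf g$ be newforms of trivial character and weights $k_1,k_2\ge2$, with $k_2\le2k_1-2$. Suppose that $p$ exactly divides both levels and that $a_p(\mathbf g)=p^{k_2/2-1}$. Take $\Pi=\mathrm{Sym}^2\mathbf f\boxtimes\mathbf g$, unitarily normalized. Its slopes are $k_1-2$, $k_1-2$ and $k_2/2-1$, and these are small. For $\chi=1$ there is one run, of length $4$, and $\Upsilon(\exp(s\,\mathrm{ord}))=-p\exp(-s)(1-\exp(-s))^2$. Hence, unconditionally,
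$$\mathscr L_{\Pi,\delta}(\langle\cdot\rangle^s)=-p\,\mathcal L_{\rm FM}(\mathbf f)^2A(1)\,s^2+O(s^3).$$
This refinement is nearly ordinary only for $k_1=k_2=2$.

For any $n$ and any weight over $\mathbb Q$, the slope is also small if it vanishes except at the inner roots of Steinberg blocks of size two. At such a root it equals $(\mu_i-\mu_{i+1})/2$.

### 2.4. Historical remarks

For $\mathrm{GL}_2$, the exceptional zero formula is due to Greenberg and Stevens [GS] in weight two, and to Stevens and to Kato, Kurihara and Tsuji in higher weight. For Hilbert modular forms see Spieß [Sp] and Barrera, Dimitrov and Jorza [BDJ]. Barrera Salazar, Graham and Williams [BGW] treat the ordinary standard L-function of $\mathrm{GL}_3$ and compare $\mathcal L$-invariants under residual and deformation hypotheses.

Parts (a) and (b) of Theorem 1.1 are a form of the familiar overconvergent evaluation maps [BDW, Ro]. The new part is (c). Families of $p$-adic L-functions were obtained by Januszewski [Ja] in the nearly ordinary case of (I). In case (II) they were obtained in [BDW] and its sequel, using non-vanishing of L-values.

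Several ideas below are borrowed.

* The logarithmic cocycles generalize those of [Sp].
* The extensions behind $\partial_{\alpha,\ell}$ go back to Breuil and Ding. Proposition 5.1 adapts Gehrmann's argument [Ge].
* Computing periods from families follows [GS] and Gehrmann and Rosso [GR].
* Lemma 3.1 is a variant of results of Kohlhaase and Schraen [KS] and Tarrach [Ta].
* The sign in Lemma 5.2 underlies twisted Lefschetz numbers [BS], which Xiang [Xi] used to construct self-dual families. We use it to prove freeness.

We do not prove the conjecture in full. Non-criticality is verified only for small slope, which excludes high symmetric powers of Steinberg forms of weight greater than $2$. For runs of odd length we obtain only the order of vanishing. The automorphic periods are not identified with Galois periods outside the polarized case, and the unitary family of [LS] is not treated.

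## 3. $p$-arithmetic homology

### 3.1. Definitions

Fix a tame level $K^p$, small enough to fix all test data and to make $K^pK$ neat for every open compact $K\subset G$. With $K_\infty$ as in [LS], put
$$\widetilde Y=\mathsf G(\mathbb Q)\backslash\big(\mathsf G(\mathbb R)/K_\infty^\circ\times\mathsf G(\mathbb A^\infty)/K^p\big),$$
where the last factor is discrete. Each $K$ acts freely, with quotient the arithmetic manifold $Y_K$.

Let $C_\bullet=\varprojlim_ZC_\bullet(\widetilde Y,\widetilde Y\setminus Z;\mathcal O_E)$, where $Z$ runs over the preimages of compact subsets of $Y_K$. For an abstract $G$-module $M$ define
$$\mathbf C(M)=C_\bullet\otimes^{L}_{\mathcal O_E[G]}M,\qquad\mathbf H_i(M)=H_i(\mathbf C(M)).$$
Finite singular chains give a second version $\mathbf C^{\rm fin}$. The tame Hecke algebra and $\pi_0=\pi_0(\mathsf G(\mathbb R))$ act on both. We write $\mathbf H^H$ for the groups attached to $\mathsf H$.

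For a $K$-module $W$, the group $\mathbf H_i(\text{c-Ind}_K^GW)$ is the Borel–Moore homology of $Y_K$ with coefficients in $W$. A triangulation of the Borel–Serre compactification computes it by a finite complex of finite sums of copies of $W$. On this complex a double coset $KzK$ acts through matrices over $\mathcal O_E[KzK]$. The same holds for finite chains.

### 3.2. Finiteness and classicality

Let $P=LN_P\supset B$ be a parabolic subgroup, with opposite radical $N^-$. A central $z\in L$ is *contracting* if $v_p(\alpha(z))\ge0$ for all roots in $N^-$.

**Lemma 3.1.** *Let $\sigma$ be a locally analytic representation of $L$ on a finite free $R$-module, with a central character.*

*(a) The complex $\mathbf C(\mathrm{Ind}_P^G\sigma)$ is perfect over $R$ and compatible with base change.*

*(b) If $R=E$ and $v_p(\sigma(z))<0$ for some contracting $z$, it is acyclic.*

*The same holds for $\mathbf C^{\rm fin}$.*

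*Proof.* For an open compact $L_0\subset L$, let $M$ be the space of locally analytic functions $G\to\sigma$ that are equivariant under $N_PL_0$ and compactly supported modulo $N_P$. A central $z$ acts on $M$ by $\tau_zF(g)=\sigma(z)F(z^{-1}g)$.

The chain complex of the subdivided enlarged building of $L$ gives a finite resolution of $\mathrm{Ind}_P^G\sigma$ by finite sums of such modules. The operator $\tau_z$ acts on this resolution and is the identity on $\mathrm{Ind}_P^G\sigma$. So it suffices to show that the cone of $\tau_z-1$ on $\mathbf C(M)$ is perfect for one $z$ in (a), and acyclic for the given $z$ in (b).

Choose $K=N_0L_0N_0^-$ with Iwahori factorization and with $N_0,N_0^-$ small. Choose a central $z_0$ that maps the Lie lattice of $N_0^-$ into $p$ times itself. Put $K_m=z_0^mKz_0^{-m}$. Let $W_m\subset M$ consist of the functions supported on $N_PK_m$ and rigid analytic on $K_m\cap N^-$. It is an orthonormalizable Banach module on which $K_m$ acts isometrically. Cutting supports into smaller pieces gives transition maps, and we claim that
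$$M=\varinjlim_m\text{c-Ind}_{K_m}^GW_m.\tag{3.1}$$

Surjectivity is local analyticity. For injectivity, start with finitely many cosets $Kg_i$. Two of their pieces of level $m$ whose supports meet can be written $K_mng_i$ and $K_mn'g_j$, with $n,n'\in N_0^-$ and $n'g_j\in uL_0ng_i$ for some $u\in N_P$. The element $u$ lies in a compact set independent of $m$, so it lies in $K_m$ for large $m$. Then the two cosets coincide. For large $m$, distinct cosets therefore have disjoint supports, which proves (3.1).

For contracting $z$, cutting followed by $\tau_z^{-1}$ is an endomorphism $U_z$ of $\text{c-Ind}_K^GW_0$. These endomorphisms commute, and (3.1) says that $M$ is obtained by inverting $U_{z_0}$. On the finite Banach complex, $U_z$ is $\sigma(z)^{-1}$ times an operator of norm at most $1$, and $U_{z_0}$ is compact.

The cone of $\tau_{z_0}-1$ is therefore the cone of the Fredholm operator $1-U_{z_0}$, which gives (a). In (b), $1-U_z$ is invertible. ∎

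**Corollary 3.2.** *A refinement of small slope is non-critical.*

*Proof.* Let $P=B$ or $P_\alpha$. The locally analytic BGG resolution [OS, Br] resolves the cokernel of the inclusion in Definition 2.1. Its terms are inductions from $P$ with central characters $\delta^{\rm sm}(w\cdot\mu)$, where $w$ lies outside the Weyl group of $L$.

Choose a simple reflection $s_{\beta,\iota}\le w$ outside that Weyl group. Then $\mu-w\cdot\mu\ge(\langle\mu^\iota,\beta^\vee\rangle+1)\,\iota\beta$. The element $\mathrm{diag}(\varpi_{\mathfrak p}1_i,1)$ attached to $\beta$ is central in $L$, and small slope makes its valuation under $\delta^{\rm sm}(w\cdot\mu)$ negative. Apply Lemma 3.1(b).

Suppose that the $i$-th step of the triangulation had different Hodge–Tate weights at some $\iota$. Its determinant would have valuation at most
$$v_p((\delta_1\cdots\delta_i)(\varpi_{\mathfrak p}))-(\mu^\iota_i-\mu^\iota_{i+1}+1)v_p(\varpi_{\mathfrak p})<0$$
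at $\varpi_{\mathfrak p}$. This is impossible in an étale $(\varphi,\Gamma)$-module. ∎

### 3.3. The cuspidal part

In cases (I) and (II), a subscript $\Pi$ denotes localization at the spherical Hecke eigenvalues of $\Pi$. Put
$$\mathcal H^i=H^i(\mathfrak g,K_\infty^\circ;V\otimes\Pi_\infty)\otimes(\Pi^{\infty p})^{K^p}.$$

**Lemma 3.3.** *For finitely generated smooth $M$ there is an isomorphism*
$$\mathbf H_i(M\otimes V^\vee)_\Pi^\vee\cong\bigoplus_j\mathrm{Ext}^j_G(M,\Pi_p)\otimes\mathcal H^{i-j},$$
*compatible with Hecke operators and long exact sequences. Finite chains give the same groups.*

*Proof.* By the theorems of Franke and of Jacquet and Shalika, the $\Pi$-part of $H^\bullet(Y_K,V)$ is cuspidal and that of the boundary cohomology is zero. So we may use finite chains.

Integration of harmonic cusp forms maps $\bigoplus_i(\Pi_p\otimes\mathcal H^i)[-i]$ equivariantly to the complex of smooth singular cochains on $\widetilde Y$ with values in $V$. On $K$-invariants this map is a quasi-isomorphism onto the $\Pi$-part. Now resolve $M$ by finite sums of modules $\text{c-Ind}_K^G1$ and apply $\mathrm{Hom}_G$. ∎

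By Bernstein's second adjointness theorem, smooth induction from $P$ has an exact right adjoint $R_P$, a twisted Jacquet functor. By regularity, $\delta^{\rm sm}$ occurs exactly once in $R_B\Pi_p$. If $T_0\subset T$ is the maximal compact subgroup, it follows that
$$\mathrm{Ext}^j_G(I^{\rm sm},\Pi_p)\cong{\textstyle\bigwedge^j}\mathrm{Hom}(T/T_0,\mathbb C).\tag{3.2}$$

The surjection $I^{\rm sm}\to\Pi_p$ and a vector of $\mathcal H^{i_0}$ give an element of the summand $j=0$ in Lemma 3.3. For non-critical $\delta$, this element defines a locally analytic class $\kappa$ supported on the $\Pi$-part. We call it a *cuspidal class*. It kills the image of $\mathbf H_{i_0}(I_\alpha)$, since $I_\alpha^{\rm sm}$ has no generic constituent.

## 4. Modular symbols and their derivatives

### 4.1. The distribution

Let $K'\subset H$ be open compact and let $M$ be an $H$-module. A $K'$-equivariant locally constant map $F:\widetilde Y_H\to M$ is a flat section of a local system. Its cap product with the fundamental class, multiplied by $\mathrm{vol}(K')$, gives a class $[F]\in\mathbf H^H_{i_0}(M)$. This class is unchanged by shrinking $K'$ or translating by $H$. Properness gives a map $\mathbf H^H_i(M)\to\mathbf H_i(M)$ for $G$-modules $M$.

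For $\varphi\in\mathcal A$ and $u\in C_c^\infty(O)$ of integral $1$, define
$$F_\varphi(y)(bh)=u(h)\,\delta(b)\,\varphi(\jmath(y)\jmath(h)^{-1}),\qquad\mathscr L_\kappa(\varphi)=\kappa([F_\varphi]).$$
The result is an $H$-invariant linear function of $u$, so it does not depend on the choice. It clearly commutes with specialization.

*Proof of Theorem 1.1(a).* Use (3.1) with $P=B$, $L_0=T_0$ and $z_0=t$. Near $1$, write $n=b(n)h(n)$ analytically, with $b(n)\in B$ and $h(n)\in H$.

For large $m$ and $n\in K_m\cap N^-$, both factors are congruent to $1$ modulo $p^{m-m_0}$, with $m_0$ fixed. Then $b(n)\in K_m$, and hence $h(n)\in K_m$. So $K'=K_m\cap H$ is transitive on $B\backslash BK_m$.

Take $u$ constant on this orbit. The volume factors combine to $\mathrm{vol}(S\cap T_0)$, which is independent of $m$. The rest of $F_\varphi$ takes values in $W_m$, and its norm is at most the analytic norm of $\varphi$ on cosets of radius $p^{m_0-m}$.

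Applying $\tau_t^{-m}$ moves the class to level $0$ without changing its image under $\kappa$, and introduces the factor $\delta(t)^{-m}$. At level $0$ the functional $\kappa$ is bounded on cycles, since it factors through the finitely generated homology of the cone of $1-U_t$. This proves continuity and the growth bound. ∎

**Lemma 4.1.** *On smooth $H$-modules there are natural maps $\mathrm{cl}:H_j(H,M)\to\mathbf H^H_{i_0+j}(M)$, compatible with connecting maps, with $\mathrm{cl}(v)=[v]$ for $j=0$. Here $H_j$ is smooth homology.*

*Proof.* For $j>0$, the functor $\mathbf H^H_{i_0+j}$ vanishes on sums of modules $\text{c-Ind}_{K'}^HE$, because the manifolds have dimension $i_0$. So $(\mathbf H^H_{i_0+j})_{j\ge0}$ is a universal homological $\delta$-functor, and the map in degree $0$ extends. ∎

Let $\varphi$ be a character, possibly with values in $E[s]/s^{e+1}$. Multiplication of chains by $\varphi\circ\jmath$, followed by $\kappa$, is a functional $\mathcal P_\varphi$ on $\mathbf H^H_{i_0}(I\otimes\varphi_p)$. The classical modular symbol is
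$$\mathscr M_\kappa(\chi,f)=\mathcal P_{\chi^\flat}(\lambda_w\,\mathrm{cl}(f)).$$
Indeed, if a differential form represents the class attached to $f$, this is the integral of its contraction with $\lambda_w$ against $w_\infty\chi$.

Since $(\lambda_w\Phi_{\chi_p})(bh)=\delta(b)\chi_p^\flat(\jmath h)^{-1}$, Theorem 1.1(b) follows from the definitions.

### 4.2. Residue classes and flips

Suppose we are given an open $H$-stable set $X^\circ\subset X$ and finitely many polynomial functions $\Delta_r:G_{\mathfrak p(r)}\to k_{\mathfrak p(r)}$ with $\Delta_r(1)=1$. We require the following.

* Each $\Delta_r$ is a left $B$-eigenfunction, with character $\nu_r$, and a right $H$-eigenfunction.
* The zero sets $D_r\subset X$ satisfy $O=X^\circ\setminus\bigcup D_r$.
* There are integers $a_r$ with $\prod_{\mathfrak p(r)=\mathfrak p}\Delta_r(bh)^{a_r}=\jmath(h)_{\mathfrak p}^{-1}$ for each $\mathfrak p$.

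For an ordered set $J$ of $e$ indices put
$$X_J=X^\circ\setminus\bigcup_{r\notin J}D_r,\qquad O_J=X_J\cap\bigcap_{r\in J}D_r.$$
We call $J$ *exceptional for $\chi$* if $\Phi_{\chi_p}$ extends to a locally constant function above $X_J$.

We use $H$-equivariant sheaves of $E$-vector spaces on $X$. Tensor products and global sections are exact, so extension classes can be multiplied, and they act on homology by connecting maps. Let $\beta_r$ be the class of
$$0\to E_{X\setminus D_r}\to E_X\to E_{D_r}\to0.$$
The product of the $\beta_r$ for $r\in J$, tensored with $E_{X_J}$, gives a map
$$H_e(H,C_c^\infty(O_J))\to H_0(H,C_c^\infty(O))=E.$$
A *residue class* for $J$ is a preimage $c_J$ of $1$.

Let $\mathrm{pr}:X\to P_\alpha\backslash G$ be the projection. Two sets $J_\pm=J_0\cup\{r_\pm\}$ differ by a *flip at $\alpha$* if:

* $X^\circ$ is a union of fibres of $\mathrm{pr}$, and every $\Delta_r$ with $r\ne r_\pm$ is a $P_\alpha$-eigenfunction;
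* $\langle\nu_{r_\pm},\alpha^\vee\rangle=1$ and $a_{r_+}=-a_{r_-}$;
* $D_{r_+}$ and $D_{r_-}$ are disjoint in $U=X_{J_0\cup\{r_+,r_-\}}$.

The functions $\Delta_{r_\pm}$ are then independent linear forms on each fibre in $U$. So the two divisors are sections of the $\mathbb P^1$-bundle $U\to U'=\mathrm{pr}(U)$. The flip is *exceptional* if $\alpha$ is special and $\Phi_{\chi_p}$ extends above $U$ to a locally constant $P_\alpha$-eigenfunction.

**Lemma 4.2.** *(a) Suppose $X_J\cong\big(\prod_{r\in J}k_{\mathfrak p(r)}\big)\times^{T'}H$, with the $D_r$ as coordinate hyperplanes. Suppose that $T'$ is the product of the coordinate torus and a torus acting trivially. Then $J$ has a residue class.*

*(b) If $J$ has a residue class, so does every subset.*

*(c) Identify $O_{J_+}$ with $O_{J_-}$ through $\mathrm{pr}$. If $c$ is a residue class for $J_+$, then $-c$ is one for $J_-$.*

*Proof.* (a) Shapiro's lemma and the Künneth formula reduce the claim to the surjectivity of
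$$H_1(k_{\mathfrak p}^\times,E)\to H_0(k_{\mathfrak p}^\times,C_c^\infty(k_{\mathfrak p}^\times)).$$
This holds because $1_{\mathcal O^\times}=1_{\mathcal O}-1_{\varpi\mathcal O}$ vanishes in the coinvariants of $C_c^\infty(k_{\mathfrak p})$.

(b) Apply the classes $\beta_r$ of the omitted indices.

(c) Functions pulled back from $U'$ have equal restrictions to the two sections. So the two extensions of $E_{U'}$ given by $\beta_{r_+}$ and $\beta_{r_-}$ have sum zero. ∎

### 4.3. The leading term

Let $\mathcal F$ be the sheaf of locally analytic sections of an equivariant vector bundle, and let $j$ be the inclusion of $X\setminus D_r$. Suppose that $g$ is a section of $j_*\mathcal F$ such that every $hg-g$, $h\in H$, extends to $X$. Then $g$ defines an equivariant map $E_{D_r}\to j_*\mathcal F/\mathcal F$, and hence a class $z(g)\in\mathrm{Ext}^1(E_{D_r},\mathcal F)$. This class is zero if $g$ extends to $X$. If $g$ is invariant, it is the push-out of $\beta_r$ under multiplication by $g$.

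Since $X$ is totally disconnected, there is a nowhere vanishing locally analytic function $\Delta_r^\natural$ with the same left character as $\Delta_r$. For $\ell\in\mathrm{Hom}(k_{\mathfrak p(r)}^\times,E)$ put
$$z_r(\ell)=z\big(a_r\,\ell(\Delta_r/\Delta_r^\natural)\big).$$
This class has values in the sheaf of locally analytic functions. It is linear in $\ell$ and independent of $\Delta_r^\natural$.

For exceptional $J$ with residue class $c_J$, define a multilinear form and a vector by
$$\mathcal B_J((\ell_r)_{r\in J})=\mathcal P_{\chi^\flat}\Big(\lambda_w\Phi_{\chi_p}\prod_{r\in J}z_r(\ell_r)\cdot\mathrm{cl}(c_J)\Big),\qquad f_J=\Phi_{\chi_p}\prod_{r\in J}z_r(\mathrm{ord})\cdot c_J.$$
The second definition makes sense because $z_r(\mathrm{ord})$ comes from locally constant functions and smooth modules. Lemma 4.1 gives
$$\mathcal B_J(\mathrm{ord},\dots,\mathrm{ord})=\mathscr M_\kappa(\chi,f_J).\tag{4.1}$$

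**Proposition 4.3.** *We have $\mathscr L_\kappa(\chi^\flat\exp(s\ell))=\mathcal B_J((\ell_{\mathfrak p(r)}))\,s^e+O(s^{e+1})$, and (1.1) holds.*

*Proof.* Work over $E[s]/s^{e+1}$. Put $\varphi=\chi^\flat\exp(s\ell)$ and $g_r=\exp(sa_r\ell(\Delta_r))$. Let $\mathcal F_r$ be the sheaf of locally analytic functions with the same left $B$-character as $g_r$. Twist the action of $H$ on it so that $g_r$ is invariant.

The product of all the $g_r$ is $\exp(-s\ell\circ\jmath)$. Multiplication by $\lambda_w\Phi_{\chi_p}\prod_{r\notin J}g_r$ is therefore an equivariant map $m$ from $E_{X_J}\otimes\bigotimes_{r\in J}\mathcal F_r$ to the sheaf with global sections $I\otimes\varphi_p$. By the definition of $c_J$,
$$\mathscr L_\kappa(\varphi)=\mathcal P_\varphi\Big(m\prod_{r\in J}z(g_r)\cdot\mathrm{cl}(c_J)\Big).$$

Put $g_r^\natural=\exp(sa_r\ell(\Delta_r^\natural))$. It extends to $X$, so $z(g_r)=z(g_r-g_r^\natural)$. This class comes from the subsheaf $s\mathcal F_r$, and its image in $s\mathcal F_r/s^2\mathcal F_r$ is $s\,z_r(\ell)$. Since $s^{e+1}=0$, the restriction of $m$ to the product of the $e$ subsheaves $s\mathcal F_r$ factors through these quotients. This proves the first formula.

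For (1.1), repeat the argument with $\ell=\mathrm{ord}$, locally constant sections and smooth homology, with $P_s$ in place of $\mathcal P_\varphi$, and without $\lambda_w$. ∎

**Proposition 4.4.** *Let $J_\pm$ differ by an exceptional flip at $\alpha$, with residue classes $\pm c$. Suppose that $\kappa$ has a period $q$ at $\alpha$. Then $\mathcal B_{J_+}=\mathcal B_{J_-}$. Both forms vanish when the argument $\ell$ in position $r_\pm$ satisfies $\ell(q)=0$.*

*Proof.* For $r\in J_0$ choose $\Delta_r^\natural$ to be a $P_\alpha$-eigenfunction. The classes $z_r(\ell_r)$ then come from $P_\alpha\backslash G$. Applying them to $\mathrm{cl}(c)$ gives a class $c'\in\mathbf H^H_{i_0+1}(C_c^{\rm la}(U'))$.

Write $\Delta=\Delta_{r_\pm}$. The remaining class $z_{r_\pm}(\ell)$ acts as $a_{r_\pm}$ times the connecting map of
$$0\to C_c^{\rm la}(U)\to\{F+v\,\ell(\Delta/\Delta^\natural)\}\to C_c^{\rm la}(U')\to0,$$
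where $F\in C_c^{\rm la}(U)$, $v\in C_c^{\rm la}(U')$, and the last map records $v$.

Put $\Psi=\lambda_w\Phi_{\chi_p}$. Since the flip is exceptional, $\Psi v\in I_\alpha$. Consider the map
$$F+v\,\ell(\Delta/\Delta^\natural)\longmapsto\Psi v+s\,\Psi\big(F-v\,\ell(\Delta^\natural)\big)\in I\big(\delta(1-s\,\ell\circ\nu_{r_\pm})\big).$$
Translation by $h\in H$ changes $\ell(\Delta)$ by a constant. So, after twisting by $\chi_p^\flat$, this map is equivariant modulo $sI_\alpha$. Because $\langle\nu_{r_\pm},\alpha^\vee\rangle=1$, it is a morphism to the extension that defines $\partial_{\alpha,-\ell}$.

Let $c''\in\mathbf H_{i_0+1}(I_\alpha)$ be the push-forward of $\Psi c'$, twisted by $\chi^\flat$. Then
$$\mathcal B_{J_\pm}=\mp a_{r_\pm}\,\kappa_\alpha(\partial_{\alpha,\ell}\,c'').$$
Both claims follow, since $a_{r_+}=-a_{r_-}$. ∎

*Proof of Theorem 1.1(c).* By Proposition 4.4, the form $\mathcal B_J$ is unchanged along the chain of flips. It vanishes whenever the argument moved at the $i$-th step kills $q_i$. The homomorphism $\ell-\ell(q_i)\,\mathrm{ord}$ kills $q_i$, so we may replace that argument by $\ell(q_i)\,\mathrm{ord}$. Now apply (4.1) and Proposition 4.3. ∎

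## 5. Periods and polarized families

In this section $\delta$ is a non-critical refinement of $\Pi$. Fix a character $\mathsf s$ of $\pi_0$ that occurs in $\mathcal H^\bullet$, and take $\mathsf s$-parts throughout. Let $b$ be the bottom cuspidal degree. By [Cl, Lemme 3.14], the $\mathsf s$-part of the archimedean cohomology has dimension $1$ in degree $b$, and its dimensions in all degrees are independent of the weight.

### 5.1. Automorphic periods

**Proposition 5.1.** *If $i_0=b$, then at each special root the nonzero cuspidal classes of $\Pi$ have a unique period, common to all of them.*

*Proof.* Let $L$ be the Levi subgroup of $P_\alpha$. By regularity, $R_{P_\alpha}I^{\rm sm}$ has exactly two constituents with the cuspidal support of the character $\delta^{\rm sm}$ of $L$. They are this character and its Steinberg twist. The character occurs in $R_{P_\alpha}I_\alpha^{\rm sm}$, and $\Pi_p$ is a quotient of $I^{\rm sm}/I_\alpha^{\rm sm}$. So the corresponding summand of $R_{P_\alpha}\Pi_p$ is the Steinberg twist. Hence
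$$\mathrm{Hom}_G(I_\alpha^{\rm sm},\Pi_p)=0,\qquad\dim\mathrm{Ext}^1_G(I_\alpha^{\rm sm},\Pi_p)=\dim\mathrm{Ext}^1_L(1,\mathrm{St})=1.$$

By Lemma 3.3, both $\mathbf H_{b+1}(I_\alpha)_\Pi$ and $\mathbf H_b(I/I_\alpha)_\Pi=\mathbf H_b(I)_\Pi$ are dual to the absolutely irreducible Hecke module $\mathcal H^b$. So $\partial_{\alpha,\ell}$ is a fixed isomorphism times a linear form in $\ell$.

For $\ell=\mathrm{ord}$, adjointness identifies the relevant class with that of the analogous extension of $1$ by $\mathrm{St}$ for $L$. A splitting would give a function $F$ on $\mathrm{SL}_2(k_{\mathfrak p})$ that changes by constants under right translation and satisfies $F(\alpha^\vee(x))-F(1)=\mathrm{ord}(x)$. This is impossible because $\mathrm{SL}_2(k_{\mathfrak p})$ is perfect. So the linear form is nonzero at $\mathrm{ord}$, and its normalization is the period. ∎

### 5.2. Freeness

From now on $(\Pi,\delta)$ is polarized. Put $\theta(g)=w_0\,{}^t(g^c)^{-1}w_0$ on each factor, with $w_0$ antidiagonal. In (II), $\theta$ also inverts the $\mathrm{GL}_1$-coordinate $z$. Let $\nu$ be the automorphic character $\eta\circ\det$ on each factor; in (II) take $\eta(z^{-2}\det g)$. Choose $K^p$ stable under $\theta$ and contained in $\ker\nu$.

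The involution $\Theta\phi=\nu\cdot(\phi\circ\theta)$ preserves $\Pi$. On chains it is given by
$$\Theta(y\otimes F)=\nu^\flat(y)\,\theta(y)\otimes\big(\nu_p^\flat\cdot(F\circ\theta)\big).$$
This acts on $\mathbf C(I(\delta))$ because $\delta=\nu_p^\flat\cdot(\delta\circ\theta)$. It commutes with $\pi_0$ because $\nu^\flat_\infty=1$.

**Lemma 5.2.** *On the $\mathsf s$-part of $H^i(\mathfrak g,K_\infty^\circ;V\otimes\Pi_\infty)$, the archimedean component of $\Theta$ acts by $u(-1)^i$, with $u$ independent of $i$.*

*Proof.* The element $w_0\in K_\infty$ acts by a scalar, so we may replace $\theta$ by the Cartan involution. This involution is $-1$ on $\mathfrak g/\mathfrak k$. Its intertwiners on $V$ and $\Pi_\infty$ commute with the maximal compact connected subgroup $K'$.

On $\mathsf G(\mathbb R)^\circ$, the representation $\Pi_\infty$ is a sum of modules $A_{\mathfrak q}(\lambda)$, permuted transitively by $\pi_0$. Their lowest $K'$-types each have multiplicity one in $\Pi_\infty$. By [VZ, §§3 and 5], the cochains of one summand take values in the product of its lowest $K'$-type with one extremal $K'$-type of $V$, which also has multiplicity one.

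The intertwiners are scalars on these two types. So $\Theta$ acts by $u(-1)^i$ on the cohomology of each summand. The constant is the same for all summands because $\Theta$ commutes with $\pi_0$. ∎

Choose a rank one projector on $(\Pi^{\infty p})^{K^p}$ that commutes with $\Theta$. By Burnside's theorem it is given by a tame Hecke operator $a$. After averaging, $a$ is $\Theta$-invariant.

Let $\mathfrak a$ be the span of the homomorphisms $\log_p\circ\lambda$, for $\theta$-invariant algebraic characters $\lambda$ of $T$. It parametrizes the polarized weights near $\mu$. Put $\mathfrak u=\mathrm{Hom}(T/T_0,E)$. Let $R$ be the algebra of a small $\theta$-stable polydisc in $\mathfrak a\times\mathfrak u$, with character $\delta_{x,y}=\delta\exp(x+y)$.

Slopes are constant on this polydisc. Call $x=\log_p\circ\lambda$ *good* if $\lambda$ is so dominant that $\mu+\lambda$ is regular and every $\delta_{x,y}$ is regular of small slope. Good points are Zariski dense near $0$, both in $\mathfrak a$ and in each line spanned by a regular dominant $\lambda$.

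**Proposition 5.3.** *There are a polydisc $\Omega\subset\mathfrak a$, an analytic map $y:\Omega\to\mathfrak u$ with $y(0)=0$, and a direct summand of $\mathbf C(I(\delta_\Omega))$, where $\delta_\Omega=\delta_{x,y(x)}$, with the following properties.*

*(a) The summand is a complex of free modules with zero differential. Its fibre at $0$ is $a\,\mathbf H_\bullet(I)_\Pi$.*

*(b) For good $x$, its fibre lies in the $\Pi_x$-part of homology, where $\Pi_x$ is cuspidal and polarized, with refinement $\delta_{x,y(x)}$.*

*Proof. Step 1: localization.* By Lemma 3.1, the spherical operators and $a$ generate a finite commutative $R$-algebra of endomorphisms of $\mathbf C(I(\delta_{x,y}))$, of its finite version, and of the cone between them. The ring of germs at $0$ is henselian. So, after shrinking, an idempotent $\mathbf e$ picks out over the origin the eigenvalues of $\Pi$ together with $a=1$. Let $C=\mathbf e\,\mathbf C(I(\delta_{x,y}))$.

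By non-criticality and Lemma 3.3, the $\mathbf e$-part of the cone is acyclic at the origin. After shrinking, it is acyclic everywhere.

*Step 2: classical fibres.* Fix $x=0$ or a good $x$, and fix $y$, with $y=0$ if $x=0$. Let $I_m$ be the smooth induction of the universal unramified twist of $\delta_{x,y}^{\rm sm}$, modulo the $m$-th power of the maximal ideal. For admissible $\Xi$, adjointness shows that $\varinjlim_m\mathrm{Ext}_G^j(I_m,\Xi)$ vanishes for $j>0$. For $j=0$ it is the generalized $\delta^{\rm sm}_{x,y}$-eigenspace of $R_B\Xi$.

Classicality passes to $I_m$ by dévissage. Hence the completion of $H_i(C|_x)$ at $y$ is dual to the $\mathbf e$-part of this eigenspace, with $\Xi=\varinjlim_KH^i_c(Y_K,V_x)$. The same holds for finite chains and ordinary cohomology.

At the origin, (3.2) and the choice of $a$ identify this space with the archimedean cohomology. By Lemma 5.2, $\Theta$ acts on it by $u(-1)^i$.

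*Step 3: parity.* Complete at the origin. Let $x_1,\dots,x_d$ be coordinates on $\mathfrak a$, and put $C_j=C\otimes^LR/(x_{j+1},\dots,x_d)$. The involution $\Theta$ is linear in the $x_j$. We therefore have equivariant exact sequences
$$0\to H_i(C_j)/x_j\to H_i(C_{j-1})\to H_{i-1}(C_j)[x_j]\to0.$$
Suppose that $\Theta=u(-1)^i$ on $H_i(C_{j-1})$ for all $i$. By Nakayama's lemma the same holds on $H_i(C_j)$. Then $\Theta$ acts on the last term by both signs, so that term is zero.

By induction, each $H_i(C)$ is finite free over $E[[x]]$. It vanishes for $i<b$ and has rank one for $i=b$. Near the origin, $H_b(C)$ is therefore the structure sheaf of the graph of an analytic map $y(x)$. The Hecke operators act on it by analytic functions of $x$. These eigenvalues are $\Theta$-invariant, since $\Theta$ is a scalar.

*Step 4: cuspidality.* Let $x$ be good. At $y(x)$ the eigenspace of Step 2 is nonzero in degree $b$. By Step 1 it maps isomorphically to ordinary cohomology, so it occurs in interior cohomology. In regular weight, interior cohomology is cuspidal [LiS]. We obtain a cuspidal $\Pi_x$ with refinement $\delta_{x,y(x)}$, on whose cohomology $\mathbf e\ne0$. It is polarized, by Step 3 and strong multiplicity one.

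*Step 5: ranks.* Restrict $C$ to the graph. Represent it near $0$ by a complex of free modules whose differentials vanish at $0$. Its rank in degree $i$ is computed by Lemma 3.3 and (3.2). The same formulas show that, at each good $x$, the $\Pi_x$-part of the homology of the fibre already has at least that dimension. So it is the whole homology, and the differentials vanish at $x$. By density they vanish identically. ∎

### 5.3. Galois periods

**Proposition 5.4.** *For every special root $\alpha$, the element $q_\alpha^{\rm Gal}$ is a period of the cuspidal classes of $\Pi$.*

*Proof.* Let $\lambda$ be $\theta$-invariant, regular and dominant. Restrict $\delta_\Omega$ to the line of $\log_p\circ\lambda$, with coordinate $x$. Let $\psi$ be its logarithmic derivative at $0$, and put $\ell=\psi\circ\alpha^\vee$.

By Proposition 5.3(a), the connecting map of $I(\delta(1+s\psi))$ vanishes on $a\,\mathbf H_\bullet(I)_\Pi$. By Lemma 3.3, this subspace generates $\mathbf H_\bullet(I)_\Pi$ under the Hecke algebra. Hence $\partial_{\alpha,\ell}=0$ on the $\Pi$-part.

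We next show that $\ell(q_\alpha^{\rm Gal})=0$. Consider the factor $\mathrm{GL}_m$ containing $\alpha$, with $\alpha$ its $i$-th root. The Galois representations at the good points glue to a pseudocharacter on a disc [Ch, Proposition 7.1.1]. On a smooth finite cover, this is the trace of a family of representations [BC, Lemma 7.8.11]. Let $v$ be a local parameter at a point above $0$, with $x=v^{m_0}\cdot\text{unit}$. The fibre there has semisimplification $\rho$.

At almost all good points the family is trianguline with parameters $\delta_{x,j}\mathrm{cyc}^{1-j}$. By [KPX, Theorem 6.3.9], its $(\varphi,\Gamma)$-module locally maps to $\mathcal R(\delta_{x,m}\mathrm{cyc}^{1-m})$ by a morphism that is nonzero on every fibre.

The fibre at $v=0$ is a successive extension, in some order, of the modules $\mathcal R(\delta_j\mathrm{cyc}^{1-j})$. By regularity there are no nonzero maps between distinct ones. So the morphism is surjective at $v=0$, and its kernel there is a successive extension of the others. By induction the family is triangulated near $v=0$.

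In $\rho$, monodromy links the pieces $i$ and $i+1$, so they belong to one irreducible constituent. The corresponding subquotient at $v=0$ is therefore that of $\rho$. Its class lifts modulo $v^{m_0+1}$. There the ratio of its parameters has been multiplied by $1+v^{m_0}\ell$, up to a nonzero scalar factor in $\ell$. The obstruction to such a lift is the cup product of $\ell$ with the class. So $\ell(q_\alpha^{\rm Gal})=0$.

On units, $\ell=\sum_\iota\langle\lambda^\iota,\alpha^\vee\rangle\log_p\circ\iota$. As $\lambda$ varies these span all additive characters of the units, unless $k$ is CM, $\mathfrak p^c=\mathfrak p$ and $m=2i$. Outside that case, the homomorphisms $\ell$ span the hyperplane $\ell(q^{\rm Gal}_\alpha)=0$. Since cuspidal classes kill $\mathbf H_{i_0}(I_\alpha)$, the proposition follows.

The remaining case occurs only in (I), where $i_0=b$. Let $q$ be the period of Proposition 5.1. It is fixed by $c$, because $\Theta$ carries $\partial_{\alpha,\ell}$ to $\partial_{\alpha,\ell\circ c}$. The element $q_\alpha^{\rm Gal}$ is fixed by $c$ as well, because the middle subquotient is conjugate self-dual up to twist. Our homomorphisms $\ell$, together with $\mathrm{ord}$, span the $c$-invariant ones, and $q$ and $q_\alpha^{\rm Gal}$ agree on them. Hence $q=q_\alpha^{\rm Gal}$. ∎

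*Proof of Theorem 2.3.* The archimedean sign selects one character $\mathsf s$. By irreducibility, the given cuspidal class is a tame Hecke translate of one fixed by $a$. Extend the latter over $\Omega$ by Proposition 5.3(a), apply the same translate, and use Theorem 1.1(a). The assertion about good points is Proposition 5.3(b). ∎

## 6. Application I: $\mathrm{GL}_n\times\mathrm{GL}_{n-1}$

### 6.1. Zeta integrals

In both cases, let $\kappa$ be the cuspidal class given by the test vectors of [LS] away from $p$, and put $\mathscr L_{\Pi,\delta}=\mathscr L_\kappa$. Let $P^\circ(\omega,\cdot)$ be the normalized local zeta integral at $p$, pulled back to $I^{\rm sm}$. It is algebraic in $\omega$.

Unfolding and the archimedean period relations [LS, §2.2, Theorems 8.3 and 10.3] give
$$\mathscr M_\kappa(\chi,f)=A(\chi)\,P^\circ(\chi_p,f).\tag{6.1}$$
In case (I), the comparison with the open orbit integral [LS, Theorem 8.5] gives, for a suitable normalization of the surjection,
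$$P^\circ(\omega,f_\omega)=\Upsilon(\omega).\tag{6.2}$$
Neither statement uses ordinarity.

### 6.2. The boundary

Fix $\mathfrak p$ and take $B$ lower triangular. Let $v_i$ be the rows of the first matrix, and $u_j$ the rows of the second with a zero appended. Put $v_0=(0,\dots,0,1)$. Up to constants, set
$$\Delta_{2i-1}=\det(v_1,\dots,v_i,u_1,\dots,u_{n-i})\quad(1\le i\le n),$$
$$\Delta_{2i}=\det(v_1,\dots,v_i,u_1,\dots,u_{n-1-i},v_0)\quad(0\le i<n).$$
Right translation by $h\in H$ multiplies each of them by $\det h$. The functions $\Delta_0$ and $\Delta_{2n-1}$ never vanish. Take $X^\circ=X$, $a_{2n-1}=0$, and $a_r=(-1)^{r+1}$ for the other $r$. Comparing characters gives $\prod\Delta_r^{a_r}=\jmath^{-1}$.

Let $J_1=\{1,3,\dots,2n-3\}$. On $X_{J_1}$, the flag of the $v_i$ modulo $v_0$ is opposite to the flag of the $u_j$. Using $H$, we can put these flags in standard position, uniquely up to the diagonal torus $T'$. Then $v_i$ is the $i$-th basis vector plus $x_iv_0$ for $i<n$, and $\Delta_{2i-1}$ is proportional to $x_i$.

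Thus $X_{J_1}\cong k_{\mathfrak p}^{n-1}\times^{T'}H$. In particular the complement of all the divisors is the open orbit, and Lemma 4.2(a) applies to $J_1$, simultaneously at all primes.

Let $\alpha$ be the root joining the indices $r$ and $r+1$. Only $\Delta_r$ and $\Delta_{r+1}$ fail to be $P_\alpha$-eigenfunctions, and they are linear on the fibres. By the three-term Plücker relation, the determinant of these two linear forms is a nonzero constant times $\Delta_{r-1}\Delta_{r+2}$. So replacing $r$ by $r+1$ is a flip whenever $r-1,r+2\notin J_0$.

Every subset of $\{1,\dots,2n-2\}$ without consecutive elements is reached from an initial part of $J_1$ by such moves, moving the largest element first. By Lemma 4.2, all these subsets have residue classes.

Comparing left and right characters also gives $\Phi_{\chi_{\mathfrak p}}=\prod_r\zeta_r(\Delta_r)$, where
$$\zeta_{2i-1}=\omega^{(2i-1)}|\cdot|^{-1/2},\qquad\zeta_{2i}=\big(\omega^{(2i)}|\cdot|^{1/2}\big)^{-1}\qquad(1\le i<n),$$
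and $\zeta_0=(\delta_1^{\rm sm}\chi_{\mathfrak p})^{-1}$, $\zeta_{2n-1}=\delta_n^{\rm sm}$. An index $r$ is exceptional precisely when $\zeta_r=1$. So sets of exceptional indices are exceptional, and so are flips between them.

### 6.3. Proof of Theorem 2.2 in case (I)

Let $J$ consist of the first, third, fifth, … indices of every run. It has $e$ elements, is exceptional, and has a residue class. Theorem 1.1, together with (6.1) and (6.2), gives part (a).

Suppose that all runs have even length. Move the elements of $J$ one step to the right, largest first. These are exceptional flips at the roots in $\mathcal E$.

Only one $\pi_0$-eigencomponent of $\kappa$ contributes on functions of sign $\chi^\flat_\infty$ [LS, §8.2], and we replace $\kappa$ by it. Since $i_0=b$, it has periods by Proposition 5.1. In the polarized case they are the $q_\alpha^{\rm Gal}$, by Proposition 5.4.

Finally, (1.1) and (6.2) give $P^\circ(\chi_p,f_J)=\Upsilon^*(\chi_p)$. Theorem 1.1(c) and (6.1) now give parts (b) and (c). ∎

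## 7. Application II: $\mathrm{GL}_{2n}$

### 7.1. Zeta integrals

Fix $\mathfrak p$. Write the row space as $W\oplus W'$, with bases $e_i$ and $e_i'$. As base point of $O$ take the flag with rows $e_1+e_1',\dots,e_n+e_n',e_n',\dots,e_1'$. Its stabilizer $S$ is the image of the diagonal torus of the diagonal $\mathrm{GL}_n$. The character $\delta$ is trivial on $S$, by our hypothesis on the $\xi_i$ and the isomorphism $\pi\cong\pi^\vee\otimes\eta$.

**Lemma 7.1.** *After scaling the surjection $I^{\rm sm}\to\Pi_p$, formula (6.2) holds in case (II).*

*Proof.* Let $Q$ be the parabolic subgroup of type $(n,n)$. On functions supported in the open cell of $Q\backslash G$, the Shalika functional is the integral over the unipotent radical, against its additive character, of a $\mathrm{GL}_n$-invariant functional $\Lambda$ on the principal series of the Levi subgroup. We claim that $\Lambda\ne0$.

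Otherwise a smaller orbit supports a Shalika functional. These orbits are analysed in the proof of [LS, Theorem 10.5], which uses ordinarity only in its last step. A contributing orbit contains an $n$-plane $Z\oplus Z_0$, where $Z_0\subset Z$ under the identification of $W'$ with $W$, and $\dim Z_0=j>0$.

The stabilizer acts on this plane through a group containing the unipotent radical of type $(2j,n-2j)$ and the Shalika group of $Z_0\oplus Z_0$. On the centre of $\mathrm{GL}(Z_0)$ the modulus characters cancel, since $jn+j(n-2j)=2j(n-j)$. So the $\mathrm{GL}_{2j}$-factor of a normalized Jacquet module of $\xi_1\times\dots\times\xi_n$ has an $\eta$-Shalika functional. The same then holds for a principal series formed from $2j$ of these characters.

Repeat this descent until a functional is nonzero on the open cell. The resulting invariant pairing forces $\xi_i\xi_{i'}=\eta_{\mathfrak p}$ for some $i,i'\le n$. Then $\xi_{i'}=\xi_{2n+1-i}$, which contradicts regularity. This proves the claim.

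By regularity again, only the open $\mathrm{GL}_n$-orbit on pairs of flags can support $\Lambda$. So $\Lambda$ restricts there to a nonzero multiple of the orbit integral.

The proof of [LS, Theorem 10.6] uses only the Godement–Jacquet functional equation, which also holds for $\xi_1\times\dots\times\xi_n$. It shows that, on functions supported in $O$, the functional $P^\circ(\omega,\cdot)$ is $\Upsilon(\omega)$ times the integral of $\Lambda$ against $\omega\circ\jmath$ over the open $H$-orbit of $Q\backslash G$. That integral is a nonzero constant, independent of $\omega$, times the integral over $O$. ∎

### 7.2. Proof of Theorem 2.2 in case (II)

Let $\alpha$ be the middle root. Forget the $n$-dimensional step of the base flag. The stabilizer $T'\subset H$ of the resulting partial flag consists of the diagonal matrices whose entries at $e_i$ and $e_i'$ agree for $i<n$. Its orbit has dimension $2n^2-n-1$, so it is open in $P_\alpha\backslash G$. Let $X^\circ\cong\mathbb P^1\times^{T'}H$ be its preimage in $X$.

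Let $\Delta_1$ and $\Delta_2$ be the minors of the first $n$ rows, in the last and first $n$ columns respectively, each divided by the $\mathrm{GL}_1$-coordinate. Then $\Delta_1/\Delta_2=\jmath^{-1}$. Their divisors in $X^\circ$ are the two sections fixed by $T'$. Each has a residue class by Lemma 4.2(a), and they differ by a flip at $\alpha$.

On the fibre, record only rows $n$ and $n+1$, in the coordinates $e_n,e_n'$. The definition of $\Phi=\Phi_{\chi_{\mathfrak p}}$ gives
$$\Phi\begin{pmatrix}1&x\\0&1\end{pmatrix}=(\delta_n^{\rm sm}\chi_{\mathfrak p})(x),\qquad\Phi\begin{pmatrix}x&1\\-1&0\end{pmatrix}=(\delta_{n+1}^{\rm sm}\chi_{\mathfrak p})(x)^{-1}.$$
Here $\delta_n^{\rm sm}=\xi_n|\cdot|^{-1/2}$ and $\delta_{n+1}^{\rm sm}=\xi_{n+1}|\cdot|^{1/2}$. So $\Phi$ extends across $D_r$ when the index $r$ is exceptional. When both indices are exceptional, $\Phi$ equals $\delta_n^{\rm sm}\circ\det$ on the fibre, and the flip is exceptional.

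Let $J$ contain one exceptional index for each prime that has one. Part (a) follows from Theorem 1.1, formula (6.1) and Lemma 7.1. In part (b), Proposition 5.4 supplies the periods, and (1.1) gives $P^\circ(\chi_p,f_J)=\Upsilon^*(\chi_p)$. Theorem 1.1(c) then gives (2.1). ∎
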